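\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathtools}
\usepackage{microtype}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathfrak V}
\newcommand{\A}{\mathfrak A}

\title[Free Burnside groups of arbitrary exponent]{An isoperimetric inequality for free Burnside groups of arbitrary exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
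Let $n$ be any exponent for which the free Burnside group $B(s,n)$ is infinite. We prove that every finite subset $F$ of $B(s+k,n)$ with at least two elements has boundary at least $c_k|F|/(\log|F|)^{6/k}$. In large rank, this is the inequality that characterizes nonamenability, up to an arbitrarily small power of a logarithm. The same estimate holds for the free groups of every variety that is not locally virtually nilpotent, and in that generality the order of its exponent is optimal. The proof uses interpolation by commutators and requires no small cancellation theory.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

The free Burnside group $B(m,n)$ is the largest group on $m$ generators in which the law $x^n=1$ holds. The question of its finiteness goes back to Burnside \cite{Burnside}. For $m\ge 2$, Novikov and Adian showed that it is infinite for all large odd $n$ \cite{NovikovAdian}, and Ivanov and Lysenok treated large even exponents \cite{Ivanov,Lysenok}. The threshold for odd exponents was brought down to $665$ by Adian \cite{Adian1979} and to $557$ by Atkarskaya, Rips and Tent \cite{ART}. Recent preprints announce further reductions, reaching $377$ \cite{JudinRocca,MMS,MM}. For small exponents such as $5$, the problem is open.

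Proofs of infiniteness have been followed by proofs of nonamenability. Adian obtained it for odd $n\ge 665$ \cite{Adian1983}, Osin proved a uniform version for large odd $n$ \cite{Osin}, and Cascioli, Shepherd and Tent reached odd $n\ge 557$ \cite{CST}. Each of these arguments draws on the inductive theory that proves infiniteness, and so inherits its restriction on $n$. This leaves the underlying question: is a free Burnside group nonamenable simply because it is infinite?

Very little seems to be known under that hypothesis alone. Gromov's theorem gives superpolynomial growth \cite{Gromov}, and its quantitative form by Shalom and Tao gives growth at least $r^{(\log\log r)^c}$ \cite{ShalomTao}. By the inequality of Coulhon and Saloff-Coste \cite{CSC}, it follows that the boundary of a large finite set $F$ has size at least $|F|^{1-o(1)}$. Nonamenability asks for $c|F|$. We close this gap up to a small power of $\log|F|$, for every exponent at once.

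\begin{maintheorem}\label{thm:main}
Let $s$ and $n$ be such that $B(s,n)$ is infinite, let $k\ge 1$, and let $X$ be the standard generating set of $B(s+k,n)$. Then every finite subset $F\subseteq B(s+k,n)$ with $|F|\ge 2$ satisfies
\begin{equation}\label{eq:main}
  \max_{x\in X}|xF\setminus F|
  \ge \frac{|F|}{640\,k^2\,(4\log_2|F|)^{6/k}}.
\end{equation}
\end{maintheorem}

The constants depend on neither $s$ nor $n$. For $k>6$, the estimate is stronger than the bound $c|F|/\log|F|$ that \cite{CSC} would give from exponential growth. It does fall short of nonamenability: we can remove neither the logarithm nor the $k$ additional generators. For the exponents covered by \cite{Adian1983,CST}, those papers prove more. The point of Theorem~\ref{thm:main} is that it applies to every exponent for which Burnside's question has a negative answer, whatever the reason. In this respect it resembles Osajda's theorem that $B(m,\ell n)$ fails property~(T) for $\ell\ge 2$ whenever $B(m,n)$ is infinite \cite{Osajda}.

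The argument extends to arbitrary laws. Write $F_m(\V)$ for the free group of rank $m$ in a variety of groups $\V$.

\begin{maintheorem}\label{thm:varieties}
Let $\V$ be a variety such that $F_s(\V)$ is not virtually nilpotent, let $k\ge 1$, and let $X$ be a free generating set of $F_{s+k}(\V)$. Then \eqref{eq:main} holds for every finite subset $F\subseteq F_{s+k}(\V)$ with $|F|\ge 2$.
\end{maintheorem}

In this generality the logarithm is necessary, and its exponent cannot be smaller than $1/(s+k)$; a metabelian variety shows this in Section~\ref{subsec:sharpness}. Estimates of this kind were known for free soluble groups, through the work of Erschler \cite{Erschler} and of Saloff-Coste and Zheng \cite{SCZ}. What is new is the case of varieties, such as those of finite exponent, whose finitely generated soluble groups are all virtually nilpotent.

By Kesten's criterion, a finitely generated group is nonamenable exactly when the return probability $P_{2t}$ of its simple random walk decays exponentially \cite{Kesten}. Let $\gamma(r)$ denote the size of the ball of radius $r$. We obtain stretched exponential bounds on both quantities, with exponents that tend to $1$.

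\begin{maincorollary}\label{cor:growth}
Under the hypotheses of Theorem~\ref{thm:main} or Theorem~\ref{thm:varieties}, there is $c>0$ such that the group of rank $s+k$ satisfies
\[
  \gamma(r)\ge \exp\bigl(c\,r^{k/(k+6)}\bigr),
  \qquad
  P_{2t}\le \exp\bigl(-c\,t^{k/(k+12)}\bigr)
\]
for all large $r$ and $t$.
\end{maincorollary}

Thus, in any variety, either all finitely generated groups have polynomial growth, or for each $\alpha<1$ the free groups of large rank grow at least like $\exp(r^\alpha)$. In particular, Grigorchuk's Gap Conjecture \cite{Grigorchuk}, that superpolynomial growth is at least $\exp(\sqrt r)$, holds for the free groups of all sufficiently large ranks in every variety. Proposition~\ref{prop:exponential} shows that growth is fully exponential unless the normal closure of a free generator is finitely generated.

\subsection{Proof strategy}\label{subsec:strategy}

Call a sequence of group elements \emph{strict} if no term lies in the subgroup generated by its predecessors. A counting argument shows that a finite set which is almost invariant under all terms of a strict sequence has size exponential in the number of terms. It therefore suffices to find long strict sequences made of short words.

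To find them, we pass from $B(s,n)$ to an infinite quotient $Q$ in which no two nontrivial normal subgroups commute. We regard the first $s$ generators of $B(s+k,n)$ as constants in $Q$ and the remaining ones as variables. A sequence of words is certainly strict if, for each word, there is an assignment of the variables at which that word is nontrivial and all earlier words are trivial.

A commutator is trivial as soon as one of its entries is. Iterated commutators therefore produce words that vanish at many prescribed points. To keep such a word nontrivial at one further point, the entries must be conjugated, and we have no bound on the length of the conjugators. The key observation is that we do not need one. If short conjugators are available, the construction succeeds. If they are not, then some commutator vanishes on a large ball without vanishing identically, and its translates form the required sequence. In both cases we obtain $K$ words of length $O(K^3)$ in one variable. Finally, two such sequences in disjoint variables can be combined so that their numbers of terms multiply, while word lengths grow only by a constant factor.

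Interpolation by commutators in simple groups is due to Maurer and Rhodes \cite{MaurerRhodes}. Balanced commutator trees appear in Barrington's theorem \cite{Barrington} and in the construction of short laws; see \cite{KozmaThom,Bradford}. The use of ascending chains of subgroups to bound growth goes back to Milnor and Rosset \cite{Milnor,Rosset}. Our counting lemma is a version, for such chains, of the edge-isoperimetric inequality in the cube \cite{Harper}.

Section~\ref{sec:preliminaries} fixes notation and constructs the quotient $Q$. Section~\ref{sec:systems} carries out the interpolation, and Section~\ref{sec:counting} contains the counting argument. The results stated above are deduced in Section~\ref{sec:boundary}.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Boundaries and random walks}\label{subsec:boundaries}

Let $G$ be a group with a finite generating set $X$. For a finite subset $F\subseteq G$, put
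\[
  \partial(F)=\max_{x\in X}|xF\setminus F|.
\]
By F\o lner's theorem \cite{Folner}, $G$ is nonamenable if and only if there is $c>0$ with $\partial(F)\ge c|F|$ for all finite $F$. We have $|g^{-1}F\setminus F|=|gF\setminus F|$ and $|ghF\setminus F|\le|gF\setminus F|+|hF\setminus F|$. Hence an element $g$ of word length at most $L$ satisfies
\begin{equation}\label{eq:lipschitz}
  |gF\setminus F|\le L\,\partial(F).
\end{equation}

The following standard consequence of an isoperimetric inequality is needed only for the second estimate in Corollary~\ref{cor:growth}.

\begin{theorem}[see {\cite[Theorem~14.3]{Woess}}]\label{thm:heat}
Suppose that $G$ is infinite and that there are $c,\varepsilon>0$ with $\partial(F)\ge c|F|/(\log|F|)^{\varepsilon}$ for all finite $F$ with $|F|\ge 2$. Then there is $c'>0$ such that the simple random walk on $G$ satisfies $P_{2t}\le\exp(-c't^{1/(1+2\varepsilon)})$ for all large $t$.
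\end{theorem}

\subsection{Notation and polynomials}\label{subsec:polynomials}

We write $[u,v]=uvu^{-1}v^{-1}$. Let $Q$ be a group with a finite generating set $S$, and let $|a|$ denote the word length of $a\in Q$. A \emph{polynomial in $d$ variables} is a word $w$ in the letters of $S$, in variables $z_1,\ldots,z_d$, and in their inverses. Its length $|w|$ is its number of letters. An element of $Q$ occurring in a polynomial is always written as a shortest word in $S^{\pm1}$. Substituting the coordinates of a point $p\in Q^d$ for the variables gives a value $w(p)\in Q$. We say that $w$ \emph{vanishes} at $p$ if $w(p)=1$.

We will repeatedly use the estimate
\begin{equation}\label{eq:commutator-length}
  \bigl|[gug^{-1},v]\bigr|\le 2|u|+2|v|+4|g|,
\end{equation}
which holds both for polynomials and for elements of $Q$. The polynomial $[gug^{-1},v]$ vanishes at every point at which $u$ or $v$ vanishes.

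Let $\A_p\A$ be the variety of all extensions of an elementary abelian $p$-group by an abelian group. It contains the wreath products $(\Z/p\Z)\wr\Z^j$. The next result is used for Theorem~\ref{thm:varieties}, but not for Theorem~\ref{thm:main}.

\begin{theorem}[Groves \cite{Groves}]\label{thm:groves}
If a variety of soluble groups contains a finitely generated group that is not virtually nilpotent, then it contains $\A_p\A$ for some prime $p$.
\end{theorem}

\subsection{A prime quotient}\label{subsec:prime}

We call a group $Q$ \emph{prime} if, for all nontrivial $a,b\in Q$, there is $g\in Q$ with
\[
  [gag^{-1},b]\ne 1.
\]
Equivalently, no two nontrivial normal subgroups of $Q$ commute elementwise.

\begin{lemma}\label{lem:prime}
Let $G$ be a finitely generated group that is not virtually nilpotent. Then $G$ has a quotient $Q$ that is not virtually nilpotent and is either prime or virtually soluble. If $G$ is a torsion group, then $Q$ is infinite and prime.
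\end{lemma}

\begin{proof}
Consider the normal subgroups $N$ for which $G/N$ is not virtually nilpotent. The union $U$ of a nonempty chain of such subgroups is again one. Otherwise $G/U$ would be finitely generated and virtually nilpotent, hence finitely presented. Then $U$ would be the normal closure of a finite set, and so would equal a member of the chain. By Zorn's lemma, $G$ has a quotient $Q$ that is not virtually nilpotent and all of whose proper quotients are.

Suppose that $Q$ is not prime, and let $M,N$ be nontrivial normal subgroups that commute. The group $Q/(M\cap N)$ embeds in $Q/M\times Q/N$ and is therefore virtually nilpotent. Since $M\cap N$ is abelian, $Q$ is virtually soluble.

A finitely generated virtually soluble torsion group is finite, whereas $Q$ is infinite because it is not virtually nilpotent. This proves the last assertion.
\end{proof}

\section{Triangular systems of polynomials}\label{sec:systems}

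Throughout this section, $Q$ is an infinite prime group with a finite generating set $S$.

\subsection{Systems and their products}\label{subsec:products}

\begin{definition}\label{def:system}
A \emph{triangular system of size $K$ in $d$ variables} consists of polynomials $w_1,\ldots,w_K$ in $d$ variables and points $p_1,\ldots,p_K\in Q^d$ such that
\[
  w_i(p_i)\ne 1 \quad\text{for all } i,
  \qquad
  w_h(p_i)=1 \quad\text{for all } h<i.
\]
Its \emph{length} is $\max_i|w_i|$.
\end{definition}

No bound is imposed on the points. This is what allows an arbitrarily long conjugator to be replaced by a single new variable.

\begin{lemma}\label{lem:product}
Suppose that there are triangular systems of sizes $K$ and $K'$, in $d$ and $d'$ variables respectively, both of length at most $L$. Then there is a triangular system of size $KK'$ in $d+d'+1$ variables, of length at most $4L+4$.
\end{lemma}

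\begin{proof}
Write the systems as $(w_i,p_i)$ and $(w'_{i'},p'_{i'})$, using disjoint sets of variables, and let $y$ be a further variable. For each pair $(i,i')$, put
\[
  W_{i,i'}=[y\,w_i\,y^{-1},w'_{i'}].
\]
By \eqref{eq:commutator-length}, this polynomial has length at most $4L+4$. The elements $w_i(p_i)$ and $w'_{i'}(p'_{i'})$ are nontrivial. Since $Q$ is prime, there is $g_{i,i'}\in Q$ such that $W_{i,i'}$ does not vanish at the point
\[
  p_{i,i'}=(p_i,p'_{i'},g_{i,i'}).
\]
Order the pairs lexicographically, and let $(h,h')$ precede $(i,i')$. If $h<i$, then $w_h(p_i)=1$. If $h=i$, then $h'<i'$ and $w'_{h'}(p'_{i'})=1$. In either case, $W_{h,h'}$ vanishes at $p_{i,i'}$.
\end{proof}

\subsection{Systems in one variable}\label{subsec:one-variable}

In one variable, conjugators have to be written as constants, so their lengths matter. The following proposition holds regardless of how long they are.

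\begin{proposition}\label{prop:one-variable}
For every power of two $K$, there is a triangular system of size $K$ in one variable, of length at most $8K^3$.
\end{proposition}

\begin{proof}
Write $K=2^e$ and denote the variable by $z$. We distinguish two cases.

\smallskip
\emph{Case 1: there are nontrivial $a,b\in Q$ with $|a|,|b|\le K^3$ such that $[gag^{-1},b]=1$ whenever $|g|<K$.}

Since $Q$ is prime, some $g$ satisfies $[gag^{-1},b]\ne 1$. Choose such a $g$ of minimal length $R$, so that $R\ge K$, and fix a word of length $R$ representing it. For $1\le i\le K$, split this word as
\[
  g=p_ig_i,\qquad |p_i|=R-i+1,\quad |g_i|=i-1,
\]
and put
\[
  w_i=\bigl[(zg_i)\,a\,(zg_i)^{-1},b\bigr].
\]
Then $w_i(p_i)=[gag^{-1},b]\ne 1$. If $h<i$, then $|p_ig_h|\le R-i+h<R$, so the minimality of $R$ gives $w_h(p_i)=1$. By \eqref{eq:commutator-length},
\[
  |w_i|\le 4K^3+4K\le 8K^3.
\]

\smallskip
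\emph{Case 2: for all nontrivial $a,b\in Q$ with $|a|,|b|\le K^3$, there is $g$ with $|g|<K$ and $[gag^{-1},b]\ne 1$.}

Since $Q$ is infinite, its Cayley graph contains a geodesic $1=q_0,q_1,\ldots,q_K$. Thus $|q_h^{-1}q_i|=|h-i|$. Fix $i\in\{1,\ldots,K\}$, and put $\lambda_t=4^{t+1}K-2K$. We prove the following claim by induction on $t$, for $0\le t\le e$.

\emph{For every set $I\subseteq\{0,\ldots,K\}\setminus\{i\}$ with $|I|=2^t$, there is a polynomial $u_I$ that vanishes at $q_h$ for all $h\in I$ and satisfies}
\begin{equation}\label{eq:tree}
  u_I(q_i)\ne 1,\qquad |u_I|\le\lambda_t,\qquad |u_I(q_i)|\le\lambda_t.
\end{equation}

For $t=0$ and $I=\{h\}$, take $u_I=q_h^{-1}z$. Its length is at most $K+1\le\lambda_0$, and its value at $q_i$ is nontrivial and has length at most $K$.

Suppose that the claim holds for some $t<e$, and let $|I|=2^{t+1}$. Split $I$ into two sets $I',I''$ of size $2^t$. The elements $a=u_{I'}(q_i)$ and $b=u_{I''}(q_i)$ are nontrivial and have length at most
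\[
  \lambda_t\le 4^eK=K^3.
\]
Hence there is $g$ with $|g|<K$ and $[gag^{-1},b]\ne 1$. Put
\[
  u_I=[g\,u_{I'}\,g^{-1},u_{I''}].
\]
This polynomial vanishes at $q_h$ for every $h\in I$ and does not vanish at $q_i$. By \eqref{eq:commutator-length}, both its length and the length of its value at $q_i$ are at most
\[
  4\lambda_t+4K=4^{t+2}K-4K\le\lambda_{t+1}.
\]
This proves the claim.

The set $I=\{0,\ldots,K\}\setminus\{i\}$ has exactly $2^e$ elements. Let $w_i=u_I$ and $p_i=q_i$. Then $w_i(p_i)\ne 1$, while $w_i(p_h)=1$ for all $h\ne i$, and $|w_i|\le\lambda_e\le 4K^3$. As $i$ varies, these polynomials and points form the required system.
\end{proof}

\begin{proposition}\label{prop:systems}
For every $j\ge 1$ and every power of two $K$, there is a triangular system of size $K^j$ in $2j-1$ variables, of length at most $40j^2K^3$.
\end{proposition}

\begin{proof}
Put $L_t=(10\cdot4^t-2)K^3$, so that $4L_t+4\le L_{t+1}$. We show by induction on $t$ that, for $1\le j\le 2^t$, there is a system of size $K^j$ in $2j-1$ variables of length at most $L_t$. For $j=1$, and in particular for $t=0$, this is Proposition~\ref{prop:one-variable}. If $2\le j\le 2^{t+1}$, write $j=j'+j''$ with $1\le j',j''\le 2^t$. Lemma~\ref{lem:product} combines the systems for $j'$ and $j''$ into one of size $K^j$ and length at most $L_{t+1}$, in
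\[
  (2j'-1)+(2j''-1)+1=2j-1
\]
variables. This completes the induction. The least $t$ with $j\le 2^t$ satisfies $4^t<4j^2$, so $L_t\le 40j^2K^3$.
\end{proof}

\section{Counting along strict sequences}\label{sec:counting}

Recall that elements $g_1,\ldots,g_N$ of a group $G$ form a strict sequence if
\[
  g_i\notin\langle g_1,\ldots,g_{i-1}\rangle,\qquad 1\le i\le N.
\]
For $i=1$, this means that $g_1\ne 1$. The terms need not commute, and the subgroups they generate need not be normal in one another. Nevertheless, for the purpose of counting they behave like the coordinate directions of a cube.

\begin{lemma}\label{lem:products-distinct}
If $g_1,\ldots,g_N$ is strict, then the $2^N$ products $g_1^{\varepsilon_1}\cdots g_N^{\varepsilon_N}$ with $\varepsilon_i\in\{0,1\}$ are pairwise distinct.
\end{lemma}

\begin{proof}
Suppose that two different lists of exponents give the same product, and let $i$ be the last index at which they differ. Cancelling the common factors on the right expresses $g_i$ in terms of $g_1,\ldots,g_{i-1}$, a contradiction.
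\end{proof}

\begin{lemma}\label{lem:counting}
If $g_1,\ldots,g_N$ is strict, then every nonempty finite set $F\subseteq G$ satisfies
\begin{equation}\label{eq:counting}
  \sum_{i=1}^N|g_iF\cap F|\le 2|F|\log_2|F|.
\end{equation}
\end{lemma}

\begin{proof}
The left side counts the pairs $(i,x)$ for which both $x$ and $g_ix$ lie in $F$. We use induction on $N$, the case $N=0$ being trivial. Put $H=\langle g_1,\ldots,g_{N-1}\rangle$, and let $F_1,\ldots,F_r$ be the nonempty intersections of $F$ with right cosets $Hx$. Write $f=|F|$ and $f_h=|F_h|$, and order the parts so that $F_1$ is a largest one.

For $i<N$, the points $x$ and $g_ix$ lie in the same coset. By the induction hypothesis, the pairs with $i<N$ therefore number at most
\[
  2\sum_{h=1}^r f_h\log_2f_h.
\]

Since $g_N\notin H$, the points $x$ and $g_Nx$ lie in different cosets. If both belong to $F$, at least one of them belongs to $F\setminus F_1$. Either point determines the other, so there are at most $2(f-f_1)$ pairs with $i=N$. For $h\ge 2$ we have $f_h\le f/2$, and hence
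\[
  2(f-f_1)=2\sum_{h=2}^r f_h\le 2\sum_{h=1}^r f_h\log_2\frac f{f_h}.
\]
Adding the two bounds gives $2f\log_2f$, as required.
\end{proof}

\section{Boundary estimates and growth}\label{sec:boundary}

\subsection{Strict sequences in relatively free groups}\label{subsec:relatively-free}

\begin{proposition}\label{prop:strict}
Let $\V$ be a variety such that $F_s(\V)$ is not virtually nilpotent. Let $k\ge 1$, and put $j=\lceil k/2\rceil$. For every power of two $K$, the group $F_{s+k}(\V)$ contains a strict sequence of $K^j$ elements, each of length at most $40j^2K^3$ in the free generators.
\end{proposition}

\begin{proof}
Put $G=F_{s+k}(\V)$, and let $Q$ be the quotient of $F_s(\V)$ given by Lemma~\ref{lem:prime}. It is infinite, belongs to $\V$, and is generated by the set $S$ of images of the $s$ free generators.

Suppose first that $Q$ is prime. This is always so when $\V$ has finite exponent. Let $(w_i,p_i)$ be the triangular system of Proposition~\ref{prop:systems}. It involves $2j-1\le k$ variables. Replace the letters of $S$ by the corresponding generators among the first $s$ free generators of $G$, and replace the variables by $2j-1$ of the remaining ones. Each $w_i$ then becomes an element $g_i\in G$ of length at most $40j^2K^3$.

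Fix $i$. Since $G$ is free in $\V$ and $Q\in\V$, there is a homomorphism $\varphi_i\colon G\to Q$ that sends the first $s$ generators to their images in $S$, the variables to the coordinates of $p_i$, and any unused generator to $1$. It satisfies $\varphi_i(g_h)=w_h(p_i)$ for every $h$. Its kernel therefore contains $g_1,\ldots,g_{i-1}$ but not $g_i$. Hence the sequence is strict.

Suppose now that $Q$ is virtually soluble. A soluble subgroup of finite index in $Q$ is finitely generated and not virtually nilpotent. Applying Theorem~\ref{thm:groves} to the variety it generates, we find that $\V$ contains $W=(\Z/p\Z)\wr\Z^j$ for some prime $p$. This group has standard generators $y,t_1,\ldots,t_j$, where $y$ generates one copy of $\Z/p\Z$. Since $j+1\le s+k$, there is an epimorphism $G\to W$ sending $j+1$ of the free generators to these elements. The $K^j$ elements
\[
  (t_1^{v_1}\cdots t_j^{v_j})\,y\,(t_1^{v_1}\cdots t_j^{v_j})^{-1},
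  \qquad 0\le v_1,\ldots,v_j<K,
\]
are linearly independent in the base group of $W$, so they form a strict sequence in any order. The same words form a strict sequence in $G$, and their lengths are at most $2jK\le 40j^2K^3$.
\end{proof}

\subsection{Arbitrary finite sets}\label{subsec:finite-sets}

We now choose the size of the strict sequence according to the size of the set.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:varieties}]
A finitely generated virtually nilpotent torsion group is finite. Hence Theorem~\ref{thm:main} is the case of Theorem~\ref{thm:varieties} in which $\V$ is defined by the law $x^n=1$.

Let $F\subseteq F_{s+k}(\V)$ be finite with $|F|\ge 2$, and put $j=\lceil k/2\rceil$. Let $K$ be the least power of two with $K^j\ge 4\log_2|F|$. Then $K\ge 2$, and minimality gives
\begin{equation}\label{eq:choice}
  K<2\,(4\log_2|F|)^{1/j}.
\end{equation}
Take the strict sequence $g_1,\ldots,g_{K^j}$ of Proposition~\ref{prop:strict}. By Lemma~\ref{lem:counting},
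\[
  \sum_{i=1}^{K^j}|g_iF\cap F|\le 2|F|\log_2|F|\le\frac{K^j}2\,|F|.
\]
Thus some term satisfies $|g_iF\setminus F|\ge|F|/2$. Its length is at most $40j^2K^3$, so \eqref{eq:lipschitz} and \eqref{eq:choice} give
\[
  \partial(F)\ge\frac{|F|}{80j^2K^3}
  \ge\frac{|F|}{640\,j^2\,(4\log_2|F|)^{3/j}}.
\]
Since $k/2\le j\le k$, this proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
The bound on $P_{2t}$ follows from \eqref{eq:main} and Theorem~\ref{thm:heat} with $\varepsilon=6/k$.

For the growth estimate, put $j=\lceil k/2\rceil$ again. Proposition~\ref{prop:strict} and Lemma~\ref{lem:products-distinct} give
\[
  \gamma\bigl(40j^2K^{j+3}\bigr)\ge 2^{K^j}
\]
for every power of two $K$. Given $r\ge 40j^2$, choose the largest such $K$ with $40j^2K^{j+3}\le r$. Then $K>\frac12(r/40j^2)^{1/(j+3)}$, so $\log_2\gamma(r)\ge c\,r^{j/(j+3)}$ for some $c>0$ depending only on $j$. Finally, $j/(j+3)\ge k/(k+6)$.
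\end{proof}

\subsection{Sharpness for varieties}\label{subsec:sharpness}

Take $\V=\A_2\A$ and $m\ge 3$. The group $F_2(\V)$ maps onto $(\Z/2\Z)\wr\Z$ and is not virtually nilpotent, so Theorem~\ref{thm:varieties} applies to $G=F_m(\V)$ with $s=2$.

The Magnus embedding realizes $G$ as a subgroup of $W=(\Z/2\Z)^m\wr\Z^m$. The standard F\o lner set $E_r\subseteq W$, built on a cube of side $r$ in $\Z^m$, has $r^m2^{mr^m}$ elements and satisfies
\[
  \sum_{x\in X}|xE_r\setminus E_r|\le \frac Cr\,|E_r|,
\]
with $C$ independent of $r$. Both sides are additive over the intersections of $E_r$ with the right cosets of $G$, so the same inequality holds for one nonempty intersection. Translating it into $G$ gives a set $F_r$ with
\[
  \partial(F_r)\le\frac Cr\,|F_r|,\qquad \log_2|F_r|\le 2m\,r^m.
\]
For $r>C$, this set has at least two elements. Consequently, an inequality $\partial(F)\ge c|F|/(\log|F|)^\varepsilon$ in $G$ forces $\varepsilon\ge 1/m$, whereas Theorem~\ref{thm:varieties} gives $\varepsilon=6/(m-2)$. Any proof that removes the logarithm from Theorem~\ref{thm:main} must therefore use a property of the Burnside law that this variety lacks.

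\subsection{A criterion for exponential growth}\label{subsec:exponential}

The loss in the growth estimate of Corollary~\ref{cor:growth} comes from paying separately for each term of a strict sequence. If the terms are conjugates of a generator along a single path, their products telescope. The symmetries of a relatively free group supply such a path under a mild hypothesis.

\begin{proposition}\label{prop:exponential}
Let $G$ be a free group of a variety, with free generators $x_1,\ldots,x_m,y$. If the normal closure of $y$ is not finitely generated, then $\gamma(2r+1)\ge 2^{r+1}$ for every $r\ge 0$.
\end{proposition}

\begin{proof}
For a word $w$ in $x_1^{\pm1},\ldots,x_m^{\pm1}$, put $y_w=wyw^{-1}$. Let $H_r$ be the subgroup generated by the $y_w$ with $|w|\le r$, and let $H_{-1}=1$. The normal closure of $y$ is the union of the $H_r$. Call $w$ \emph{essential} if $y_w\notin H_{|w|-1}$. By hypothesis, there are arbitrarily long essential words.

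We claim that every prefix $v$ of an essential word $w=vu$ is essential. Let $\varphi$ be the endomorphism of $G$ that fixes each $x_i$ and sends $y$ to $uyu^{-1}$. Then $\varphi(y_{v'})=y_{v'u}$ for every word $v'$. If $y_v\in H_{|v|-1}$, applying $\varphi$ gives $y_w\in H_{|w|-1}$, which is impossible.

Hence, for every $r$, there is a word $w=a_1\cdots a_r$ all of whose prefixes $w_0,\ldots,w_r$ are essential. The sequence $y_{w_0},\ldots,y_{w_r}$ is then strict. By Lemma~\ref{lem:products-distinct}, the elements
\[
  y_{w_0}^{\varepsilon_0}\cdots y_{w_r}^{\varepsilon_r}\,w
  =y^{\varepsilon_0}a_1y^{\varepsilon_1}\cdots a_ry^{\varepsilon_r},
  \qquad \varepsilon_i\in\{0,1\},
\]
are pairwise distinct, and each has length at most $2r+1$.
\end{proof}

\end{document}
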